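# Complete Stokes data of the first Painlevé hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Costin, Costin and Huang computed the Stokes multiplier $i\sqrt{6/(5\pi)}$ of Painlevé I. We treat every equation of the Painlevé I hierarchy. For the equation of order $2g$ we prove that the full $2g$-parameter transseries is Borel summable outside finitely many directions and converges after summation. We compute all its nonlinear Stokes maps. We also obtain a closed formula for the Stokes multipliers of the power series solution, and show that for large $g$ more than 16% of them vanish.

## 1. Introduction

Define differential polynomials $R_k[u]$, without constant term for $k\ge1$, by
$$R_0=1,\qquad 2R_{k+1}'=\tfrac12R_k'''-4uR_k'-2u'R_k .$$
The $g$-th equation of the hierarchy, or multicritical string equation, is
$$4R_{g+1}[u]+t=0.\tag{P$_g$}$$
It has order $2g$. For $g=1$ it is $u''=6u^2+t$.

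### Previous results

* **$g=1$.** The multiplier was found by Kapaev and Kitaev [K, KK] and derived without linearization in [CCH]. Bittmann [Bi] proved sectorial normalization. Closed formulas for the two-parameter Stokes maps were obtained from large-order analysis and exact WKB arguments [T1, BSSV, SV]. The recent paper [IT] develops them under analytic assumptions. The rigorous WKB results [AMNO, ALM] concern zero-parameter solutions of second-order equations.
* **$g=2$.** Grava, Kapaev and Klein [GKK] computed the exponentially small differences between tritronquée solutions.
* **General $g$.** Formal general solutions and Stokes geometry are studied in [T2, KKNT]. Costin's general theorem [Co] sums transseries containing only decaying exponentials, under a nonresonance condition, and does not evaluate Stokes constants. Matrix-model calculations predict one-instanton coefficients [ST, GS]. Kager, Rodrigues, Schiappa, Schwick and Tamarin [KRSST] derive nonlinear Stokes data of cluster type by eigenvalue-tunnelling arguments and test them numerically.

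### What is new

Theorems A, B and C below hold for every $g$, with no summability, nonresonance or genericity hypothesis. I know of no earlier proof of A or B for any $g\ge2$, or of C for general $g$. To my knowledge the list of Stokes directions in B(i) and the positive proportion of vanishing multipliers in C(iii) are also new as statements. The main theorem of [CCH] corresponds to the case $g=1$ of C(i).

Unlike [CCH], the proof uses the Lax pair. Matching with Weber functions at double turning points follows [K, T1]. The matrix identity in §6 is the wall-crossing mechanism of [GMN].

## 2. Results

### Coordinates

Put $n=g+\frac32$, $\alpha_k=4^{-k}\binom{2k}k$, $\lambda=1+z^2$, and
$$b_0(\lambda)=\sum_{k=0}^g\alpha_k\lambda^{g-k},\qquad B(z)=b_0(1+z^2),\qquad \varphi(z)=\int_0^z2s^2B(s)\,ds .$$
Let $S=-S$ be the set of zeros of $B$. By Lemma 1 below they are simple, and
$$\varphi(\zeta)=-B(0)\,\zeta/n\qquad(\zeta\in S).\tag1$$

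Write $t=-4\alpha_{g+1}\rho^{2g+2}$, $x=2\rho^{2g+3}$, and
$$b=\sum_{k=0}^g\rho^{-2k}R_k\lambda^{g-k},\qquad a=-\tfrac12\sum_{k=1}^g\rho^{-2k-1}R_k'\lambda^{g-k}.$$
Define $y\in\mathbb C^S$ by
$$m(z):=a-z(b-b_0)=x^{-1/2}B(z)\sum_{\zeta\in S}\frac{y_\zeta}{z-\zeta}.\tag2$$
Since $R_k=-4^{1-k}u^{(2k-2)}+\cdots$, the $y_\zeta$ are coordinates on the phase space of (P$_g$). The leading coefficient in (2) gives
$$u=-\tfrac12\rho^2(1+h),\qquad h=-2x^{-1/2}\sum_\zeta y_\zeta .\tag3$$

For $\sigma\in\mathbb C^S$ put
$$\nu_\zeta(\sigma)=-B'(\zeta)\sigma_\zeta\sigma_{-\zeta},\qquad v_\zeta(x;\sigma)=\sigma_\zeta\,e^{2x\varphi(\zeta)}x^{-\nu_\zeta(\sigma)}.\tag4$$
Then $\nu$ is odd, meaning $\nu_{-\zeta}=-\nu_\zeta$, and $\nu(v)=\nu(\sigma)$.

For $\theta\in\mathbb R$, a *$\theta$-trajectory* is a curve on which $\operatorname{Im}(e^{i\theta}\varphi)$ is constant, oriented so that $\operatorname{Re}(e^{i\theta}\varphi)$ increases. The trajectories issuing from the critical points $S\cup\{0\}$ are the ascending and descending *rays*. A *connection* is a trajectory joining two critical points. We call $\theta$ *singular* if it has a connection. If $\gamma$ is a connection from $\zeta$ to $\eta$, then $-\gamma$ is one from $-\eta$ to $-\zeta$.

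**Theorem A (summation).** There are $r>0$ and a unique formal series
$$\hat M(x,v)=v+\sum_{k\ge1}x^{-k/2}M_k(v),$$
with $M_k$ holomorphic in $|v|<r$, such that $y=\hat M(x,v(x;\sigma))$ formally solves (P$_g$).

Let $\theta_1<\theta_2$ be consecutive singular directions. Then $\hat M$ is Borel summable in $x$, uniformly in $v$, in the directions $\arg x\in(\theta_1,\theta_2)$. Its sum $M$ is holomorphic for $|v|<r$ and large $x$ in each closed subsector of $\theta_1-\frac\pi2<\arg x<\theta_2+\frac\pi2$. The function $y=M(x,v(x;\sigma))$ solves (P$_g$) wherever $|v|<r$.

Expanding in $v$ gives the transseries with all $2g$ exponentials, growing and decaying. Its termwise Borel sum therefore converges for $|v|<r$.

### The map attached to a connection

Let $\ell$ be an ascending ray from $\zeta\in S$. Choose $\beta=\sqrt{B'(\zeta)}$ and the argument so that
$$\arg\big(2\zeta\beta(z-\zeta)\big)\to-\theta/2\quad\text{as }z\to\zeta\text{ on }\ell.\tag5$$
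With $\nu=\nu(\sigma)$, define along $\ell$
$$f_\ell(z;\sigma)=-\frac{\sqrt{2\pi}\,\beta\,\sigma_{-\zeta}}{\Gamma(1-\nu_\zeta)}\,\big(2\zeta\beta(z-\zeta)\big)^{-2\nu_\zeta}\prod_{\chi\in S\setminus\{\zeta\}}\Big(\frac{\zeta-\chi}{z-\chi}\Big)^{2\nu_\chi},$$
where each factor of the product equals 1 at $\zeta$. For an ascending ray from $0$ put $f_\ell=\prod_{\chi\in S}(1-z/\chi)^{-2\nu_\chi}$.

Let $\gamma$ be a connection from $\zeta\ne0$ to $\eta\in S\cup\{0\}$. Put
$$V=f_\gamma(z)f_{-\gamma}(-z),\qquad \delta=-\frac{\log(1+V)}{2\pi i},\qquad G(z)=\frac{(z-\zeta)(z+\eta)}{(z-\eta)(z+\zeta)}.$$
The quantity $V$ does not depend on $z\in\gamma$. It equals $\sigma_{-\zeta}\sigma_\eta$ times an entire function of $\nu$, where $\sigma_0:=1$.

Define $\log G$ off $\gamma\cup-\gamma$ by $\log G(\infty)=0$. Subscripts $l,r$ denote left and right boundary values. Put
$$k=\lim_{z\to\zeta,\ z\in\gamma}\Big(\log G_l+\log G_r-2\log\big(2\zeta\beta(z-\zeta)\big)\Big),\qquad \Lambda=e^{-k\delta}\,\frac{\Gamma(1-\nu_\zeta-\delta)}{\Gamma(1-\nu_\zeta)}.$$
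Define $\sigma'=\mathfrak S_\gamma(\sigma)$ by
$$\sigma'_{-\zeta}=\Lambda\sigma_{-\zeta},\qquad \sigma'_\zeta=\Lambda^{-1}\Big(\sigma_\zeta-\frac{\delta}{B'(\zeta)\sigma_{-\zeta}}\Big),\tag6$$
$$\sigma'_\chi=G(\chi)^{2\delta}\sigma_\chi\qquad(\chi\ne\pm\zeta,\pm\eta).\tag7$$
If $\eta\ne0$, define $\sigma'_{\pm\eta}$ by (6) with $(\gamma,\zeta)$ replaced by $(-\gamma,-\eta)$. The map is holomorphic where $V$ is small and all $|\nu_\chi|<3/4$.

Let $\Sigma$ be the union of $\mathbb R$, of $S$, and of the horizontal half-lines that start at the points of $S\setminus i\mathbb R$ and point away from $i\mathbb R$.

**Theorem B (Stokes maps).**

(i) Distinct points $\zeta,\eta\in S\cup\{0\}$ are joined by a connection if and only if the open segment $(\zeta,\eta)$ misses $\Sigma$. The connection is unique, and runs from $\zeta$ to $\eta$ when $e^{i\theta}(\zeta-\eta)>0$.

(ii) Let $M_\pm$ be the sums in the directions $\theta\pm0$, with $\theta$ singular. If $\pm\gamma$ are the only connections in direction $\theta$, then
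$$M_-(x,v(x;\sigma))=M_+\big(x,v(x;\mathfrak S_\theta\sigma)\big)\tag8$$
with $\mathfrak S_\theta=\mathfrak S_\gamma$. This holds for $|v(x;\sigma)|<r/2$ and large $x$ in closed subsectors of $|\arg x-\theta|<\pi/2$.

(iii) For any singular $\theta$, (8) holds with a finite composition $\mathfrak S_\theta=\mathfrak S_{\gamma_p}\circ\dots\circ\mathfrak S_{\gamma_1}$. Here $\pm\gamma_1,\dots,\pm\gamma_p$ are the connections into which $\theta$ splits under a generic perturbation of $B$, in increasing order of direction. The constants in (6) and (7) are their limits along a sequence of perturbations tending to zero.

### The Stokes multipliers

The power series solution is $\sigma=0$. Given $\zeta\in S$, choose $\theta$ with $e^{i\theta}\zeta>0$, and let $h_\pm$ be the sums of this solution in the directions $\theta\pm0$. Put $X=2B(0)\zeta x/n$, with $X^{1/2}>0$ on $\arg x=\theta$.

Define the *Stokes multiplier* by $\mu_\zeta=2X^{1/2}x^{-1/2}\,\mathfrak S_\theta(0)_\zeta$, where $\mathfrak S_\theta=\mathrm{id}$ if $\theta$ is not singular. By (3) and (8), it is the coefficient of the one-instanton term $X^{-1/2}e^{-X}$ in $h_+-h_-$.

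Call $\zeta$ *visible* if $(0,\zeta)$ misses $\Sigma$, and *hidden* if $(0,\zeta)$ meets $\Sigma\setminus S$. A zero in the first quadrant is visible exactly when its argument exceeds that of every lower zero in that quadrant.

**Theorem C.**

(i) If $\zeta$ is visible, then, with the principal square root,
$$\boxed{\ \mu_\zeta=-2i\,\zeta^2\sqrt{\frac{1+\zeta^{-2}}{\pi\,(g+3/2)}}\ }$$
and $h_+-h_-=\mu_\zeta X^{-1/2}e^{-X}(1+o(1))$ in closed subsectors of $|\arg X|<\pi/2$.

(ii) If $\zeta$ is hidden, then $\mu_\zeta=0$.

(iii) For all large $g$, more than 16% of the $2g$ points of $S$ are hidden.

A point can be neither visible nor hidden only if two points of $S$ have the same argument. In that case B(iii) gives its multiplier.

For $g=1$ we have $\zeta^2=-3/2$, the variable $X$ is that of [CCH], and the formula gives $\mu=i\sqrt{6/(5\pi)}$.

## 3. Geometry: proof of Theorem B(i)

We use the following standard facts on trajectories of a polynomial [St].

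* Removing all rays leaves finitely many domains. The map $e^{i\theta}\varphi$ sends each conformally onto a horizontal strip or half-plane.
* The union of the rays contains no cycle, by the maximum principle. Its components, as vertices, and the strips, as edges, form a tree.
* A ray that escapes to infinity is stable under small changes of $\theta$ and of the coefficients.

In particular no connection joins $\zeta$ directly to $-\zeta$, since it would form a cycle with its negative.

Put $W=-n\varphi/B(0)$.

**Lemma 1.** We have $\lambda W'=2nz(W-z)$. The set $S$ avoids $\mathbb R\cup[-i,i]$, and for $\zeta\in S$,
$$W(\zeta)=\zeta,\qquad B'(\zeta)=\frac{B(0)}{\zeta(1+\zeta^2)}.$$

*Proof.* The polynomial $b_0$ is the polynomial part of $\lambda^g(1-1/\lambda)^{-1/2}$, and $\varphi$ is odd. Hence at infinity
$$\varphi=\lambda^n/n-2\alpha_{g+1}\lambda^{1/2}+O(\lambda^{-1/2}).\tag9$$
The operator $\lambda\,d/dz-2nz$ kills $\lambda^n$. So the polynomial $\lambda\varphi'-2nz\varphi$ has degree at most 2, and its expansion at $0$ shows that it equals $2B(0)z^2$. This is the differential equation.

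The location of $S$ follows from $b_0>0$ on $\lambda\ge0$. Evaluating the equation and its derivative at $\zeta$ gives the last two formulas. ∎

Let $\mathcal Q$ be the open first quadrant, where $0<\arg\lambda\le2\arg z<\pi$. On $\mathcal Q$ put
$$J(z)=\int_z^\infty(1+s^2)^{-n}ds=\tfrac12\lambda^{1-n}j,\qquad j=\int_1^\infty\tau^{-n}(\lambda\tau-1)^{-1/2}d\tau .$$
Since $\arg\lambda\le\arg(\lambda\tau-1)\le2\arg z$, we have $j\ne0$ and $-\arg z\le\arg j\le-\frac12\arg\lambda$.

Lemma 1 gives $W=z+\lambda^n(J-J(0))$. Put $E=J(0)/J$. Then $W'=2nz\lambda^{n-1}J(1-E)$, so the critical points in $\mathcal Q$ are the points where $E=1$. Moreover
$$d(\log E-E)=K\,dW,\qquad K^{-1}=\tfrac n2\,z\lambda j^2 .\tag{10}$$
The bounds on $\arg j$ give $\arg\lambda-\arg z\le\arg K^{-1}\le\arg z$. Therefore $\operatorname{Re}K>0$ on $\mathcal Q$.

On the imaginary axis, $|J(is)|=\int_s^\infty(\tau^2-1)^{-n}d\tau$ is strictly decreasing for $s>1$. So $B$ has at most one zero $is_*$ with $s_*>0$, and $|E|>1$ above it. Put $s_*=\infty$ if there is none. The real function $W(is)/i$ increases on $(-s_*,s_*)$.

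**Lemma 2.** Each $\zeta\in S\cap\mathcal Q$ is joined to $-\bar\zeta$ by a connection on which $\operatorname{Im}W$ is constant and which crosses the segment $(0,is_*)$.

*Proof.* Near $\zeta$, (10) gives $(E-1)^2\sim2K(\zeta-W)$. Of the two rays on which $\zeta-W>0$, choose the one with
$$E-1\sim-\sqrt{2K(\zeta-W)}.\tag{11}$$
Since $\operatorname{Re}K>0$, this ray starts in $|E|<1$. By (10), $|Ee^{1-E}|$ decreases strictly from 1 while the ray stays in $\mathcal Q$. On $|E|=1$ we have $|Ee^{1-E}|\ge1$, so $|E|<1$ persists.

Hence the ray meets no other critical point in $\mathcal Q$. It also stays bounded, because $J\to0$ at infinity. So it reaches $\partial\mathcal Q$.

It cannot reach $\mathbb R$, where $W$ is real, nor a point $is$ with $s\ge s_*$. It therefore reaches $(0,is_*)$. Reflection in the imaginary axis completes the connection. ∎

Consider the foliation $\operatorname{Im}W=\text{const}$. Since $W$ is injective on $(0,is_*)$, distinct points of $S\cap\mathcal Q$ have distinct imaginary parts. The components of the union of rays are therefore:

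* the star at $0$;
* one component for each pair $\{\zeta,-\bar\zeta\}$;
* the crosses at $\pm is_*$, if $s_*<\infty$.

The imaginary axis between $-is_*$ and $is_*$ meets these components in order, and its intermediate pieces lie in strips. These strips already connect all vertices of the tree, so there are no other strips. Two consecutive strips share exactly the connection of Lemma 2 or its negative, or else only the point $0$.

Thus $W$ maps the union of the strips and these connections bijectively onto
$$\{w:|\operatorname{Im}w|<\max_{S}\operatorname{Im}\zeta\}\setminus\Sigma .$$
The inverse map tends to $\zeta$ at each boundary point $w=\zeta\in S\cup\{0\}$. So every segment $(\zeta,\eta)$ missing $\Sigma$ lifts to a connection.

Conversely, the horizontal connections are those just found. A non-horizontal connection cannot enter a half-plane domain, because in one direction it would never leave it. So it lies in the union above, and its image is a segment missing $\Sigma$. Together with (1), this proves B(i). ∎

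We also record a direction. Let $\zeta$ be visible, and let $z$ be the point of its connection to $0$ where $W=(1-\epsilon)\zeta$. Then
$$z-\zeta\sim-\sqrt{\epsilon/n}\ \zeta\sqrt{1+\zeta^{-2}}\qquad(\epsilon\downarrow0).\tag{12}$$
For $\zeta\in\mathcal Q$, continue (11) to $|\arg(\zeta-W)|<\pi$ and use $E'(\zeta)=2/(\lambda j)$. This gives $z-\zeta\sim-\sqrt{\epsilon\lambda/n}$, which is (12). The other quadrants follow by symmetry. For $\zeta=\pm is_*$ the connection lies on $i\mathbb R$, and (12) follows from Lemma 1.

## 4. The linear problem

In §§4–6, $B$ may be any even monic polynomial of degree $2g$ close to the given one, with $b_0,S,\varphi$ defined from it.

Fix $r$ so that $|\nu_\zeta(y)|\le\frac12$ for $|y|\le4r$. For fixed $\theta$, all estimates are for $x\to\infty$ with $|\arg x-\theta|\le\frac\pi2-\epsilon$. They are uniform in $|y|\le4r$ and locally uniform in $B$.

Given $(x,y)$, define $a,b$ by (2). Let $c$ be the polynomial part, in $\lambda$, of $(z^2b_0^2-a^2)/b$. Consider
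$$\frac{d\Psi}{d\lambda}=x\begin{pmatrix}a&b\\c&-a\end{pmatrix}\Psi .\tag{13}$$
Its solutions are entire, and the determinant of two solutions is constant.

Write $c=z^2(2b_0-b)+c^*$ and
$$H=a^2+bc-z^2b_0^2=m(z)m(-z)+bc^* .$$
Both $c^*$ and $H$ have degree less than $g$ in $\lambda$, with coefficients $O(1/x)$. The residue of $xH/B$ at $\zeta$ is $\nu_\zeta(y)+O(x^{-1/2})$.

Substitute $\Psi=z^{-1/2}TY$, where $T=2^{-1/2}\begin{pmatrix}1&1\\z&-z\end{pmatrix}$. This gives
$$\frac{dY}{dz}=\begin{pmatrix}p_0&p_+\\p_-&-p_0\end{pmatrix}Y,\qquad p_0=x\varphi'+xc^*,\qquad p_\pm=2zx\,m(\pm z)\pm xc^*+\frac1{2z}.\tag{14}$$

Descending trajectories that escape to infinity do so in one of $2g+3$ directions. By the classical theory of irregular singular points [Wa, Si], each such direction and each branch of $z^{1/2}$ determine a unique recessive solution
$$\psi=z^{-1/2}e^{x\varphi}\,T\,(e_1+o(1)),\qquad e_1=(1,0)^{\mathsf T}.\tag{15}$$
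It is holomorphic in the parameters, and its asymptotic expansion may be differentiated with respect to them.

**Lemma 3.** For the original $B$, the determinants of pairs of solutions (15) are constant along solutions of (P$_g$).

*Proof.* In this proof use unscaled variables, with $\rho^2\lambda$ renamed $\lambda$:
$$b=\sum_{k=0}^g R_k\lambda^{g-k},\qquad a=-b'/2,\qquad c=(\lambda+2u)b-b''/2 .$$
Put $A=\begin{pmatrix}a&b\\c&-a\end{pmatrix}$ and $U=\begin{pmatrix}0&1\\\lambda+2u&0\end{pmatrix}$. For arbitrary $u$, the recursion gives
$$A'=[U,A]-2R_{g+1}'U_\lambda,\qquad (a^2+bc)'=-2R'_{g+1}b .$$
So (P$_g$) makes $\Psi_\lambda=2A\Psi$ and $\Psi_t=U\Psi$ compatible. Fixing the integration constants at $u=0$, we also get
$$a^2+bc=\lambda^{2g+1}+\tfrac t2\lambda^g+O(\lambda^{g-1}).$$
Scaling by $\rho$ and conjugating by $\operatorname{diag}(\rho^{-1/2},\rho^{1/2})$ therefore turns $\Psi_\lambda=2A\Psi$ into (13). By (9), the normalization (15) becomes
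$$\psi\sim2^{-1/2}\lambda^{-1/4}(1,\lambda^{1/2})^{\mathsf T}\exp(2\lambda^n/n+t\lambda^{1/2}).$$

The vector $\psi_t-U\psi$ is a recessive solution, so it is a multiple of $\psi$. The factor is $\partial_t\log\psi_1-\psi_2/\psi_1$. Both terms are $\lambda^{1/2}+o(1)$; for the second, use $Y_2/Y_1=O(z^{-2})$ in (14). Thus $\psi_t=U\psi$. Since $U$ is traceless, the lemma follows. ∎

For odd $\nu\in\mathbb C^S$ put $\omega_\nu=\sum_\zeta\nu_\zeta\,dz/(z-\zeta)$, which is $O(z^{-2})\,dz$ at infinity. For $z$ not on an ascending ray, define a solution of (13) by
$$\Phi^\nu(z)=z^{1/2}\exp\Big(-\int_\infty^z\omega_\nu\Big)\,\psi .$$
The integral and the branch of $z^{1/2}$ are taken along the descending trajectory from $z$, and $\psi$ is the solution (15) at its end. Here $z$ labels the solution; it is not its argument. The definition does not depend on the branch of $z^{1/2}$.

Let $d(z)=\operatorname{dist}(z,S)$.

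**Lemma 4.** Fix $r_0>0$. There is a constant $C_0$ with the following property. If the descending trajectory from $z$ stays in $\{|z|\ge r_0,\ d\ge d_0\}$, where $d_0\ge C_0|x|^{-1/2}$, then
$$T(z)^{-1}\,\Phi^{\nu(y)}(z)\big|_{\lambda=1+z^2}=e^{x\varphi(z)}\big(e_1+O(|x|^{-1/2}/d_0)\big).$$

*Proof.* In this region $|p_0|\asymp|x||z|^{2g+1}d$ and $p_\pm=O(|x|^{1/2}|z|^{2g})$. The eigenvalues $\pm\Delta$ of the matrix in (14) satisfy
$$\Delta^2=(x\varphi')^2+4z^2x^2H+2xa+\frac1{4z^2}.$$
Hence
$$\Delta=x\varphi'+xH/B+O(|x|^{-1/2}d^{-2})=x\varphi'+\omega_{\nu(y)}/dz+O(|x|^{-1/2}d^{-2}).$$

The eigenvectors $(1,p_-/(p_0+\Delta))^{\mathsf T}$ and $(-p_+/(p_0+\Delta),1)^{\mathsf T}$ form a matrix $I+O(|x|^{-1/2}d^{-1})$. By Cauchy's estimate its derivative is $O(|x|^{-1/2}d^{-2})$. In this basis (14) reads
$$Z'=\Big((x\varphi'+\omega_{\nu(y)}/dz)\operatorname{diag}(1,-1)+O(|x|^{-1/2}d^{-2})\Big)Z .$$

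For large $C_0$, the real part of $x\varphi+\int\omega_{\nu(y)}$ increases along the trajectory from infinity to $z$. So the Volterra equation for $Z\exp(-x\varphi-\int\omega_{\nu(y)})$, with value $e_1$ at infinity, has kernel $O(|x|^{-1/2}d^{-2})$.

The trajectory lies on a real algebraic curve of degree $2g+3$, so its length in any disc is at most a constant times the radius. Therefore $\int d^{-2}|dz|=O(1/d_0)$, and iteration gives the estimate. ∎

## 5. Exact normal coordinates

**Proposition 5.** Let $\theta$ be nonsingular. For large $x$ there is a holomorphic map $v=N_\theta(x,y)=y+o(1)$ with the following property. Define $\sigma$ from $v$ by (4), and put $\Phi=\Phi^{\nu(v)}$. Then
$$\det(\Phi(z),\Phi(-z))=-z\quad\text{off the rays},\tag{16}$$
$$\Phi_l(z)-\Phi_r(z)=-if_\ell(z;\sigma)\,\Phi(-z)\quad\text{on each ascending ray }\ell.\tag{17}$$
The map $N_\theta$ is locally constant in $\theta$. For the original $B$, $\sigma$ is constant along solutions of (P$_g$).

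*Proof.* **Step 1: the exponents.** Let $L$ be a trajectory that is not a ray. For $z\in L$,
$$d_L(\nu):=-z^{-1}\det(\Phi^\nu(z),\Phi^\nu(-z))=d_L(0)\exp\Big(-\int_L\omega_\nu\Big).$$
This depends only on the domain containing $L$, and $d_{-L}=d_L$. Since $\det T=-z$, Lemma 4 gives $d_L(\nu(y))=1+O(x^{-1/2})$.

In a half-plane, $\int_L\omega_\nu=0$. Moving $L$ to infinity in Lemma 4 then gives $d_L=1$ exactly.

Root the tree of strips at $0$. Each strip corresponds to its endpoint $\zeta\in S$ farther from the root. For $L$ in that strip, $\int_L\omega_\nu$ is $\pm2\pi i$ times the sum of $\nu$ over $\zeta$ and its descendants. The $g$ equations $\log d_L(\nu)=0$ are thus triangular. They have a unique odd solution $\nu=\nu(y)+O(x^{-1/2})$, holomorphic in $(x,y)$.

From now on $\nu$ denotes this solution and $\Phi=\Phi^\nu$. Then (16) holds.

**Step 2: the jumps.** If $z$ is on an ascending ray, then $\Phi$ is continuous at $-z$. By (16),
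$$\Phi_l-\Phi_r=s(z)\Phi(-z),\qquad s=z^{-1}\det(\Phi_l,\Phi_r),\qquad ds=-2s\,\omega_\nu .$$

Consider a ray from $0$. In the two adjacent sectors, each of angle $2\pi/3$, we have $\Phi\sim z^{1/2}\Xi_l$ and $\Phi\sim z^{1/2}\Xi_r$ for fixed solutions $\Xi_l,\Xi_r$. Apply (16) with $z$ in the left sector and $e^{-i\pi}z$ in the right one. This gives $s(0)=\det(\Xi_l,\Xi_r)=-i$, as (17) requires.

For a ray from $\zeta\in S$ put $\xi=2\zeta\beta x^{1/2}(z-\zeta)$, and define $v_{-\zeta}$ by
$$s(z)\sim\frac{i\sqrt{2\pi}\,\beta\,v_{-\zeta}}{\Gamma(1-\nu_\zeta)}\,e^{2x\varphi(\zeta)}\,\xi^{-2\nu_\zeta}\qquad(z\to\zeta).\tag{18}$$
We must show that the two ascending rays from $\zeta$ give the same value, and that $\nu(v)=\nu$. Then (17) follows.

**Step 3: consistency.** Put
$$F(z)=(\Phi(z),\Phi(-z)),\qquad \mathsf L(s)=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad \mathsf U(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix}.$$
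Number the four rays at $\zeta$ counterclockwise as $0,1,2,3$, starting with $\ell$, and continue $\arg\xi$ counterclockwise. Define $s_j$ by $s(z)\sim s_j\xi^{-2\nu_\zeta}$ on rays $0,2$ and by $s(-z)\sim s_j\xi^{2\nu_\zeta}$ on rays $1,3$.

In each quadrant, $F$ is asymptotic to a fixed pair of solutions times $\operatorname{diag}(\xi^{-\nu_\zeta},\xi^{\nu_\zeta})$. One circuit around $\zeta$ gives
$$\mathsf L(s_0)\mathsf U(s_1)\mathsf L(s_2)\mathsf U(s_3)=\operatorname{diag}(e^{2\pi i\nu_\zeta},e^{-2\pi i\nu_\zeta}).$$
Hence
$$s_2=-e^{2\pi i\nu_\zeta}s_0,\qquad 1+s_0s_1=e^{-2\pi i\nu_\zeta}.$$

On ray 2, the data $(\beta,\xi)$ in (18) become $(-\beta,e^{-i\pi}\xi)$. So the first identity says that $v_{-\zeta}$ is well defined.

On the negative of ray 1 they become $(-i\beta,e^{-i\pi/2}\xi)$. The reflection formula for $\Gamma$ then gives
$$s_0s_1=\nu_\zeta(v)\,\frac{e^{-2\pi i\nu_\zeta}-1}{\nu_\zeta}.$$
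The fraction is nonzero for $|\nu_\zeta|<1$, with value $-2\pi i$ at $0$. So the second identity gives $\nu_\zeta(v)=\nu_\zeta$.

**Step 4: $v=y+o(1)$.** By compactness it suffices to treat sequences $x\to\infty$ along which $y$, $B$ and $\arg x$ converge. On compact sets of $\xi$, (14) converges to
$$\frac{dY}{d\xi}=\begin{pmatrix}\xi/2&P\\Q&-\xi/2\end{pmatrix}Y,\qquad P=\beta y_\zeta,\quad Q=-\beta y_{-\zeta}.\tag{19}$$
Put $\kappa=PQ=\lim\nu_\zeta$.

As $z\to\zeta$ on $\ell$, let $\Xi_l,\Xi_r,\Xi_0$ be the limits of
$$e^{-x\varphi(\zeta)}\xi^{\nu_\zeta}\Phi_l(z),\qquad e^{-x\varphi(\zeta)}\xi^{\nu_\zeta}\Phi_r(z),\qquad e^{x\varphi(\zeta)}\xi^{-\nu_\zeta}\Phi(-z).$$
These are solutions of (13). Apply Lemma 4 on the two descending rays from $\zeta$ and on the descending ray $-\ell$. It shows that the vectors $T^{-1}\Xi$ are bounded at fixed large $|\xi|$ on the corresponding rays. So they are bounded on compact sets of $\xi$.

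By the same lemma, any subsequential limits $Y_l,Y_r,Y_0$ solve (19) and satisfy
$$Y_{l},\,Y_r=e^{\xi^2/4}\xi^{\kappa}(e_1+O(1/\xi))\quad\text{on }\arg\xi=\vartheta+\tfrac\pi2,\ \vartheta-\tfrac\pi2\text{ respectively},$$
$$Y_0=e^{-\xi^2/4}\xi^{-\kappa}(e_2+O(1/\xi))\quad\text{on }\arg\xi=\vartheta .$$
Here $e_2=(0,1)^{\mathsf T}$ and $\vartheta=\lim(\arg x-\theta)/2\in(-\frac\pi4,\frac\pi4)$.

These solutions are recessive, hence unique. In terms of parabolic cylinder functions, their first components are
$$e^{i\pi\kappa/2}D_\kappa(-i\xi),\qquad e^{-i\pi\kappa/2}D_\kappa(i\xi),\qquad -PD_{-\kappa-1}(\xi).$$
The connection formula [DLMF, §12.2]
$$e^{i\pi\kappa/2}D_\kappa(-i\xi)-e^{-i\pi\kappa/2}D_\kappa(i\xi)=-\frac{i\sqrt{2\pi}}{\Gamma(-\kappa)}D_{-\kappa-1}(\xi)$$
gives $Y_l-Y_r=-i\sqrt{2\pi}\,Q\,Y_0/\Gamma(1-\kappa)$. The case $P=0$ follows by continuity. Comparing with (18), we get $v_{-\zeta}-y_{-\zeta}\to0$.

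**Step 5: invariance.** Steps 1 and 2 determine $\nu$ and $\sigma$ from the determinants of the solutions (15), by formulas that do not otherwise involve $x$. The branches of the logarithms cannot change along a continuous path. So $\sigma$ is a first integral by Lemma 3. The formulas are locally constant in $\theta$, because the rays are stable. ∎

## 6. Crossing a singular direction

First write $\mathfrak S_\gamma$ in the variables $v$. By (4),
$$V=v_{-\zeta}v_\eta\,e^{-2x(\varphi(\eta)-\varphi(\zeta))}x^{\nu_\eta-\nu_\zeta}\times(\text{an entire function of }\nu),$$
where $v_0=1$ and $\nu_0=0$. So $V$, $V/v_{-\zeta}$ and $V/v_\eta$ are exponentially small in closed subsectors of $|\arg x-\theta|<\pi/2$. By (6) and (7), in such subsectors
$$\mathfrak S_\gamma:\ v\mapsto v+O(e^{-\epsilon'|x|})\tag{20}$$
for some $\epsilon'>0$, uniformly in $|v|\le4r$.

**Proposition 6.** Let $\theta$ be singular and let $N_\pm=N_{\theta\pm0}$. Let $\sigma^\pm$ be the parameters that these maps assign to $(x,y)$, with $|y|\le3r$ and $x$ large in a closed subsector of $|\arg x-\theta|<\pi/2$. Then $\sigma^+=\mathfrak S_\theta\sigma^-$, with $\mathfrak S_\theta$ as in Theorem B.

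*Proof.* **One pair of connections.** Suppose that the only connections are $\gamma:\zeta\to\eta$ and $-\gamma$. Let $\nu^\pm,\Phi^\pm,F^\pm$ be the objects of §5 on the two sides of $\theta$.

Off the $\theta$-rays, both $\Phi^\pm(z)$ are multiples of the same solution (15). Both satisfy (16), and $\nu^+-\nu^-=o(1)$. Hence $\int_L\omega_{\nu^+-\nu^-}=0$ on each $\theta$-strip.

So $\nu^+-\nu^-$ has sum zero on each component of the union of rays. For some small number $\delta$ it follows that
$$\omega_{\nu^+-\nu^-}=\delta\,d\log G,\qquad \Phi^+=G^{-\delta}\Phi^- .\tag{21}$$
Comparing the jumps (17) on the rays from the points $\chi\ne\pm\zeta,\pm\eta$ gives (7), with this $\delta$.

Take a small disc around an interior point of $\gamma$. For $\theta'$ close to $\theta$, exactly two rays cross it: the ascending ray from $\zeta$ and the descending ray from $\eta$. The height $\operatorname{Im}(e^{i\theta'}\varphi)$ increases to the left, and $\operatorname{Im}\big(e^{i\theta'}(\varphi(\eta)-\varphi(\zeta))\big)$ has the sign of $\theta'-\theta$. So the ray from $\zeta$ is on the left for $\theta'<\theta$ and on the right for $\theta'>\theta$.

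Put $s^\pm=-if_\gamma(z;\sigma^\pm)$ and $q^\pm=-if_{-\gamma}(-z;\sigma^\pm)$. By (17), crossing both rays from right to left multiplies $F^-$ and $F^+$ respectively by
$$\mathsf U(-q^-)\mathsf L(s^-)=\begin{pmatrix}1+V&-q^-\\s^-&1\end{pmatrix},\qquad \mathsf L(s^+)\mathsf U(-q^+)=\begin{pmatrix}1&-q^+\\s^+&1-s^+q^+\end{pmatrix},$$
where $V=V(\sigma^-)$.

By (21), the second matrix equals the first multiplied on the left by $\operatorname{diag}(G_r^{\delta},G_r^{-\delta})$ and on the right by $\operatorname{diag}(G_l^{-\delta},G_l^{\delta})$. Since $\log G_l-\log G_r=-2\pi i$, we obtain
$$e^{2\pi i\delta}(1+V)=1,\qquad s^+=G_l^{-\delta}G_r^{-\delta}s^-,\qquad q^+=G_l^{\delta}G_r^{\delta}q^- .$$

The first equation identifies $\delta$, since $\delta$ and $V$ are small. Letting $z\to\zeta$ in the second gives $\sigma^+_{-\zeta}=\Lambda\sigma^-_{-\zeta}$. Together with $\nu^+_\zeta=\nu^-_\zeta+\delta$, this gives (6) where $\sigma^-_{-\zeta}\ne0$, and then everywhere by continuity. If $\eta\ne0$, the third equation gives the formulas at $-\eta$ in the same way.

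**The general case.** Fix $\theta_-<\theta<\theta_+$ so close that, for $\theta'\in[\theta_-,\theta_+]\setminus\{\theta\}$, no difference of two critical values of $e^{i\theta'}\varphi$ is real.

The $g$ critical values, one from each pair $\pm\zeta$, are local coordinates on the space of polynomials $B$. Indeed, a variation of $\varphi$ has the form $z^3p(z^2)$ with $\deg p<g$, and it vanishes on $S$ only if $p=0$.

We can therefore choose $B_j\to B$ whose differences of critical values are pairwise non-parallel, except as forced by oddness. Each singular direction of $B_j$ carries exactly one pair $\pm\gamma$. Those in $(\theta_-,\theta_+)$ tend to $\theta$.

Pass to a subsequence along which the ordered list of endpoints of these connections is fixed. The connections lift segments under polynomials that converge to $\varphi$. So we may assume that each converges to a chain of $\theta$-connections of $B$.

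They also lie on algebraic curves of bounded degree, so the variation of $\arg(z-\chi)$ along them is bounded. Thus the logarithms in (6), (7) and $V$ are bounded, and we may assume that all the constants converge.

For $B_j$, the first part expresses $N_{\theta_+}$ as the ordered composition of the maps $\mathfrak S_\gamma$, applied to $N_{\theta_-}$. At first this holds only for $|x|$ larger than a bound depending on $j$. But by (20) and the uniformity in Proposition 5, both sides are holomorphic on a connected domain independent of $j$. The identity extends to that domain, and we let $j\to\infty$. ∎

## 7. Proof of Theorems A and B

Return to the original $B$. Let $I=(\theta_1,\theta_2)$ lie between consecutive singular directions. The maps $N_\theta$, $\theta\in I$, glue to a map $N_I$. It is defined for large $x$ in closed subsectors of $(\theta_1-\frac\pi2,\theta_2+\frac\pi2)$, and it tends to the identity.

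So $N_I$ has an inverse $M_I=\mathrm{id}+o(1)$ on $|v|\le2r$. By Proposition 5, $M_I(x,v(x;\sigma))$ solves (P$_g$). Proposition 6 gives (8).

The definition (18) is unchanged when $\theta$ and $\arg x$ both increase by $4\pi$. Hence the $M_I$ are bounded functions on finitely many sectors covering a punctured neighbourhood of $\tau=x^{-1/2}=0$. They take values in the Banach space of bounded holomorphic maps on $|v|<r$. By (20) and Proposition 6, consecutive ones differ by $O(e^{-\epsilon'/|\tau|^2})$.

The Ramis–Sibuya theorem [Ba] states that such functions have a common asymptotic series in $\tau$, with $k$-th remainder $O(C^k\Gamma(1+k/2)|\tau|^k)$. Call this series $\hat M$. Each sector has opening greater than $\pi$ in $x$. By Watson's theorem [Ba], $M_I$ is therefore the Borel sum of $\hat M$ in the directions of $I$. Passing to asymptotic series in the differential equation shows that $\hat M$ is a formal solution.

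For uniqueness, let $\hat M_1$ be another such series. Then $\hat M^{-1}\circ\hat M_1$ maps the family (4) to itself. Written in the variables $\sigma$, it is therefore independent of $x$. Each Taylor coefficient of its difference from the identity is a formal sum of terms $e^{cx}x^{-k/2}(\log x)^j$ with $k\ge1$. Such a sum has zero derivative only if it is zero. So $\hat M_1=\hat M$. ∎

## 8. Proof of Theorem C

Suppose that $\sigma$ is supported on $\{\chi\in S:e^{i\theta}\chi>0\}$. Then $\nu(\sigma)=0$.

Consider a factor of $\mathfrak S_\theta$ with endpoints $\chi\to\chi'$. By (1), $e^{i\theta}(\chi-\chi')>0$. So $\sigma_{-\chi}\sigma_{\chi'}=0$, and hence $V=\delta=0$.

By (6) and (7), the factor has only two effects. It adds a multiple of $\sigma_{\chi'}$ to $\sigma_\chi$, and, if $\chi'\neq0$, a multiple of $\sigma_{-\chi}$ to $\sigma_{-\chi'}$. In particular it preserves the support condition. If $\chi'=0$, then $V/\sigma_{-\chi}=-\sqrt{2\pi}\beta$ at $\nu=0$, and the effect is
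$$\sigma_\chi\mapsto\sigma_\chi+\frac{i}{\sqrt{2\pi}\,\beta}.\tag{22}$$

**(ii)** Start from $\sigma=0$. By induction on the factors, $\mathfrak S_\theta(0)_\zeta$ can be nonzero only if a chain of $\theta$-connections leads from $\zeta$ to $0$. By B(i), the segment $(0,\zeta)$ then meets $\Sigma$ only in $S$. So $\mu_\zeta=0$ for hidden $\zeta$.

**(i)** Let $\zeta$ be visible. No point of $S$ lies between $0$ and $\zeta$, so only the connection $\zeta\to0$ contributes to $\sigma_\zeta$. This connection persists under perturbation, and it is unique because there are no cycles. It therefore occurs exactly once in $\mathfrak S_\theta$, and (22) gives $\mathfrak S_\theta(0)_\zeta=i/(\sqrt{2\pi}\beta)$.

Lemma 1 gives $\beta^2$, and (5) with (12) fixes the sign of $\beta$:
$$x^{1/2}\beta=-\frac{\sqrt{B(0)\zeta x}}{\zeta^2\sqrt{1+\zeta^{-2}}}=-\frac{\sqrt{nX/2}}{\zeta^2\sqrt{1+\zeta^{-2}}}.$$
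Substituting into $\mu_\zeta=2iX^{1/2}/(\sqrt{2\pi}\,x^{1/2}\beta)$ gives the stated formula.

By (8), $M_-(x,0)=M_+(x,v)$ with $v=v(x;\mathfrak S_\theta(0))$. All components of $v$ other than $v_\zeta$ are exponentially smaller than $v_\zeta$. Also $M_+(x,v)-M_+(x,0)=v+o(|v|)$. Now (3) gives the asymptotics of $h_+-h_-$.

**(iii)** We first locate most of the zeros. The coefficients $\alpha_k$ are positive and decreasing, and $\alpha_g\sim(\pi g)^{-1/2}$.

By the Eneström–Kakeya theorem, the zeros of $b_0$ lie in $|\lambda|\le1$. The product of their moduli is $\alpha_g$, so all but $o(g)$ of them have modulus $1-o(1)$.

By the Erdős–Turán inequality [ET], the discrepancy of their arguments is
$$O\Big(\sqrt{g^{-1}\log\big(\alpha_g^{-1/2}\textstyle\sum_{k\le g}\alpha_k\big)}\Big)=o(1).$$
Thus $S\cap\mathcal Q$ is asymptotically distributed as $\sqrt{e^{is}-1}$, with $s$ uniform in $(0,\pi)$. This point has argument $(s+\pi)/4$ and positive imaginary part.

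Next we find one low zero with a larger argument than many of these. The beta integral shows that $B(z)$ is a constant multiple of $\int_0^1(1+z^2(1-s^2))^g\,ds$. With $z=w/\sqrt g$, this integral converges locally uniformly to
$$\frac{\sqrt\pi\,e^{w^2}\operatorname{erf}w}{2w}.$$
The function $\operatorname{erf}$ has a zero $w_1=1.45061\ldots+1.88094\ldots i$ [DLMF, Table 7.13.1], with $\arg w_1>0.913$. By Hurwitz's theorem, $B$ has a zero $\zeta_*=(w_1+o(1))/\sqrt g$.

Every $\zeta\in S\cap\mathcal Q$ with $\operatorname{Im}\zeta>\operatorname{Im}\zeta_*$ and $\arg\zeta<\arg\zeta_*$ is hidden, because $(0,\zeta)$ crosses the half-line starting at $\zeta_*$. The limiting proportion of such zeros is
$$\frac{4\arg w_1}{\pi}-1>0.16 .$$
The other quadrants are symmetric, and at most two points of $S$ lie on the axes. ∎
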